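\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{\textbf{Stable-like L\'evy processes and their sharp Lieb--Thirring inequalities}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It has been known since the work of Laptev and Weidl \cite{LW} that the Lieb--Thirring inequality for $-\Delta-V$ holds with the semiclassical constant, in every dimension, once its order $\gamma$ is at least $3/2$. For the fractional operators $(-\Delta)^s-V$, $0<s<1$, the inequality goes back to Daubechies \cite{Dau}, but its best constant appears not to have been found for any choice of the parameters, see \cite{FrankReview}.

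In this paper we prove that, for every dimension $d$ and every $s\in(0,1)$, the best constant is the semiclassical one for all $\gamma$ beyond a finite threshold $\gamma_0(d,s)$. The same constant works with an arbitrary magnetic field, and the result extends to a class of L\'evy processes whose exponents are Pick functions. It is derived from a pointwise comparison of Riesz means, which is false for the Laplacian. For the Cauchy process on the line we show that the threshold is at least $2$, and we find infinitely many non-equivalent potentials that give equality at $\gamma=2$. The optimal threshold is not determined.

\bigskip
\noindent{\it Keywords:} Lieb--Thirring inequalities, fractional Laplacian, L\'evy processes, Pick functions, semigroup domination.

\medskip
\noindent{\it AMS 2020 subject classifications: 35P15, 81Q10, 60G51, 60G52.}
\end{abstract}

\section{Introduction}

Generators of symmetric L\'evy processes serve as kinetic energies in quantum mechanics. Brownian motion gives the non-relativistic energy $-\Delta$, the Cauchy process gives the ultra-relativistic energy $\sqrt{-\Delta}$, and the isotropic stable processes give the whole family $(-\Delta)^s$. A basic question is how much negative spectrum an attractive potential $V\ge0$ can create. The answer is the Lieb--Thirring inequality
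\begin{equation}\label{LT}
\tr\big((-\Delta)^s-V\big)_-^\gamma\le L_{\gamma,d,s}\int_{\R^d}V(x)^{\gamma+\frac{d}{2s}}\,\dd x ,
\end{equation}
where $x_\pm=\max(\pm x,0)$ and $L_{\gamma,d,s}$ denotes the best constant. Inequalities of this type underlie the theory of stability of matter, see for example \cite{LT,Dau,LY,FLS}. The Weyl asymptotics for strong potentials (see \cite[Section 3.2]{FrankReview}) show that
\begin{equation}\label{Lcl}
L_{\gamma,d,s}\ge L^{\rm cl}_{\gamma,d,s}:=\frac1{(2\pi)^d}\int_{\R^d}(1-|\xi|^{2s})_+^\gamma\,\dd\xi ,
\end{equation}
and the problem of deciding when equality holds is as old as the inequality.

For $s=1$ equality holds whenever $\gamma\ge3/2$. This was proved in \cite{LT,AL} for $d=1$ and by Laptev and Weidl \cite{LW} for all $d$; see also \cite{BL}, and \cite{Stubbe} for $\gamma\ge2$. These proofs use ordinary differential equations, the splitting of $|\xi|^2$ into one-dimensional symbols, or the fact that $|\xi|^2$ has constant Hessian. None of this is available when $s<1$. In that case upper bounds on $L_{\gamma,d,s}$ can be found in \cite{Dau,FL,FHJN}, and magnetic fields can be included at the price of a larger constant \cite{FrankDom}. However, Frank's survey \cite[Section 4.2]{FrankReview} records that no sharp constant seems to be known for any $s<1$, and we are not aware of one having been found since.

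In this paper we show that
\[
L_{\gamma,d,s}=L^{\rm cl}_{\gamma,d,s}\qquad\text{for all } d\ge1,\quad 0<s<1,\quad \gamma\ge\gamma_0(d,s),
\]
with a finite $\gamma_0(d,s)$, and that magnetic fields do not increase the constant. The number $\gamma_0$ could be computed from the proof, but it would be very large and we do not evaluate it. In particular we do not find the best constant for $\gamma=1$.

One preliminary estimate uses the idea behind the meromorphic L\'evy processes of Kuznetsov, Kyprianou and Pardo \cite{KKP}, which has its roots in Rogers \cite{Rogers}. If the jump density is a mixture of exponentials, then the exponent is governed by a Pick function. It can therefore be followed into the complex plane, and the kernels of the process become superpositions of exponentials. In \cite{KKP} this is used to solve exit problems; the Pick structure has lately been applied to Dirichlet eigenvalue problems as well \cite{KW,DFGP}. Here we use it to control the transition density at complex times by the density at a real time. We then show that this control is inherited by the amount of return density that is \emph{lost} to killing or to a magnetic field. That is what is needed to invert a Laplace transform without losing its sign.

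\bigskip

The paper is arranged as follows. In Section \ref{sec:class} we define our class of processes and study their densities in complex time, and in Section \ref{sec:examples} we list the operators to which the results apply. Section \ref{sec:deficit} contains the main estimate. It is converted into a pointwise inequality for Riesz means in Section \ref{sec:riesz}, and into the sharp Lieb--Thirring inequality in Section \ref{sec:LT}. Finally, in Section \ref{sec:cauchy} we use rational Pick functions to solve a family of examples exactly and to bound the threshold from below.

\section{Stable-like processes with Pick exponents}\label{sec:class}

Recall that a complete Bernstein function without drift and killing has the form
\begin{equation}\label{psi}
\psi(z)=\int_{(0,\infty)}\frac{z}{z+\tau}\,\sigma(\dd\tau),\qquad z\in\mathbb{C}\setminus(-\infty,0],
\end{equation}
where $\sigma$ is a non-zero positive measure which integrates $(1+\tau)^{-1}$. It is a Pick function, that is, it maps the upper half-plane into itself. It is also the Laplace exponent of a subordinator $\eta$, so that $\E[e^{-\lambda\eta_t}]=e^{-t\psi(\lambda)}$; see \cite{SSV}. Running the Brownian motion with generator $\Delta$ in $\R^d$ on the independent clock $\eta$ gives a L\'evy process with semigroup $P_t=e^{-tT}$, where $T=\psi(-\Delta)$.

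For $w=re^{\ii\varphi}$ with $|\varphi|<\pi$, the convolution kernel of $(w-\Delta)^{-1}$ is
\[
Y_w(y)=\int_0^{e^{-\ii\varphi/2}\infty}(4\pi v)^{-d/2}\exp\Big(-\frac{|y|^2}{4v}-wv\Big)\dd v,\qquad y\neq0 .
\]
It is holomorphic in $w$, and for $0<\kappa\le\cos(\varphi/2)$ it satisfies
\begin{equation}\label{Y}
|Y_w(y)|\le\int_0^\infty(4\pi v)^{-d/2}\exp\Big(-\frac{\kappa|y|^2}{4v}-\kappa rv\Big)\dd v .
\end{equation}
The jump density of our process is $\int\tau Y_\tau(y)\sigma(\dd\tau)$. When $d=1$ we have $Y_w(y)=e^{-\sqrt w|y|}/(2\sqrt w)$, so this is a mixture of exponentials, as in \cite{KKP}. Unlike in that paper, we need the mixture to be present on all scales.

\begin{definition}
Let $0<\alpha\le\beta<1$. A function (\ref{psi}) belongs to the class $\PP(\alpha,\beta)$ if
\begin{equation}\label{scaling}
R^\alpha\psi(\lambda)\le\psi(R\lambda)\le R^\beta\psi(\lambda),\qquad \lambda>0,\ R\ge1 .
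\end{equation}
\end{definition}

{\bf Until Section \ref{sec:cauchy} we assume that $\psi\in\PP(\alpha,\beta)$. The letters $c$, $C$, $N$ denote positive constants which depend only on $d,\alpha,\beta$ and may change from line to line.}

\medskip

For $\re t>0$ the operator $P_t$ is the convolution with
\[
p_t(y)=\frac1{(2\pi)^d}\int_{\R^d}e^{\ii\xi\cdot y-t\psi(|\xi|^2)}\,\dd\xi .
\]
The map $t\mapsto p_t$ is holomorphic, both pointwise and in $L^2(\R^d)$, and $\partial_tp_t=-Tp_t$.

\begin{theorem}[Densities in complex time]\label{thm:free}
${}$
\begin{itemize}
\item[(i)] If $\re z>0$, then $|\arg\psi(z)|\le|\arg z|$ and $\cos(\arg z)\,\psi(|z|)\le|\psi(z)|\le\sqrt2\,\psi(|z|)$.
\item[(ii)] Let $\re t>0$ and $\vartheta=\re t/(2|t|)$, and let $\Gamma$ be the positively oriented boundary of the sector $|\arg z|<\vartheta$. Then
\begin{equation}\label{mixture}
p_t(y)=\frac1{2\pi\ii}\int_\Gamma\big(1-e^{-t\psi(z)}\big)Y_{-z}(y)\,\dd z,\qquad y\ne0 .
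\end{equation}
\item[(iii)] Assume that $\psi(1)=1$ and put $n=d/2+4$. Then
\begin{equation}\label{free}
|\partial_t^jp_t(y)|\le C|t|^np_a(y),\qquad \re t\ge1,\quad a\in[1,2],\quad j=0,1,2,\quad y\in\R^d .
\end{equation}
\end{itemize}
\end{theorem}

\begin{proof}
The argument of $z/(z+\tau)$ lies between $0$ and $\arg z$, and its modulus lies between $|z|/(|z|+\tau)$ and $\sqrt2$ times this number. Integration in $\tau$ gives (i).

Let us prove (ii). Since $\cos(\arg t)=2\vartheta$, we have $|\arg t|\le\pi/2-2\vartheta$. By (i), $|\arg(t\psi(z))|\le\pi/2-\vartheta$ in the closed sector. Together with (i) and (\ref{scaling}), this shows that $e^{-t\psi(z)}$ is bounded there and decays faster than any power of $|z|$. Cauchy's formula gives
\[
e^{-t\psi(|\xi|^2)}=-\frac1{2\pi\ii}\int_\Gamma\frac{e^{-t\psi(z)}}{|\xi|^2-z}\,\dd z,\qquad\xi\ne0 .
\]
Put $\kappa=\sin(\vartheta/2)$. On $\Gamma$ we have $\big||\xi|^2-z\big|\ge\kappa(|\xi|^2+|z|)$. Moreover, for $|\arg z|\ge\vartheta$ the bound (\ref{Y}) applies to $Y_{-z}(y)$. It is $O(|z|^{-1/2})$ at zero and decays exponentially in $|z|^{1/2}$ at infinity, locally uniformly in $y\ne0$. We may therefore invert the Fourier transform under the integral sign, by testing against functions in $C_c^\infty(\R^d\setminus\{0\})$. This gives (\ref{mixture}) without the term $1$. That term contributes nothing, as one sees by closing the contour outside the sector.

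To prove (iii) we write $\lambda=\min(1,|y|^{-2})$ and $\omega(y)=\lambda^{d/2}\psi(\lambda)$. It is enough to show that
\begin{equation}\label{two}
|p_t(y)|\le C|t|^n\omega(y)\quad(\re t\ge\tfrac12),\qquad\qquad p_a(y)\ge c\,\omega(y)\quad(1\le a\le2),
\end{equation}
since the derivatives in $t$ are then handled by Cauchy's estimate.

For $|y|\le1$ the first bound holds because $\omega(y)=1$ and $\psi(r)\ge r^\alpha$ for $r\ge1$. Let $|y|>1$. On $\Gamma$, with $r=|z|$, part (i) and (\ref{scaling}) give
\[
|1-e^{-t\psi(z)}|\le\sqrt2\,|t|\psi(r)\le\sqrt2\,|t|\psi(\lambda)(1+r|y|^2).
\]
We insert this and (\ref{Y}) into (\ref{mixture}) and integrate first in $r$, which yields
\[
|p_t(y)|\le C|t|\psi(\lambda)\int_0^\infty v^{-d/2}e^{-\kappa|y|^2/(4v)}\Big(\frac1{\kappa v}+\frac{|y|^2}{\kappa^2v^2}\Big)\dd v\le C|t|\,\kappa^{-d/2-3}\,\omega(y).
\]
As $\kappa\ge\vartheta/\pi\ge1/(4\pi|t|)$, the first bound in (\ref{two}) follows.

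For the second bound, note that for $0<\varepsilon<1$ and $x\ge0$
\[
(1-e^{-x})-2(1-e^{-\varepsilon x})-2\varepsilon(1-e^{-x/\varepsilon})\le\ind(\varepsilon\le x\le1/\varepsilon).
\]
Indeed, the second term outweighs the first for $x>1/\varepsilon$, and the third does so for $x<\varepsilon$. Put $x=\lambda\eta_a$ and take expectations. We have $a\psi(\lambda)\le2$, and $1-e^{-u}\ge 2u/5$ on $[0,2]$. Using also $1-e^{-u}\le u$ and (\ref{scaling}), we find
\[
\mathbb{P}(\varepsilon\le\lambda\eta_a\le1/\varepsilon)\ge a\psi(\lambda)\big(\tfrac25-2\varepsilon^\alpha-2\varepsilon^{1-\beta}\big)\ge\tfrac15\psi(\lambda)
\]
for a suitable $\varepsilon=\varepsilon(\alpha,\beta)$. Since $\lambda|y|^2\le1$, it follows that
\[
p_a(y)=\E\big[(4\pi\eta_a)^{-d/2}e^{-|y|^2/(4\eta_a)}\big]\ge\tfrac15\psi(\lambda)\Big(\frac{\varepsilon\lambda}{4\pi}\Big)^{d/2}e^{-1/(4\varepsilon)} .\qedhere
\]
\end{proof}

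For real $t$ the bounds (\ref{two}) are known in greater generality \cite{BGR}. For $\psi(z)=z^s$, complex-time bounds were obtained in \cite{ZZ,Merz}.

\section{Examples of dominated operators}\label{sec:examples}

\begin{definition}
Let $\Omega\subset\R^d$ be measurable, and regard $L^2(\Omega)$ as a subspace of $L^2(\R^d)$. Let $H\ge0$ be a self-adjoint operator in $L^2(\Omega)$, and put $Q_t=e^{-tH}\ind_\Omega$ for $\re t\ge0$. We say that $H$ is {\it dominated} by $T$ if $|Q_tf|\le P_t|f|$ almost everywhere, for all $t>0$ and $f\in L^2(\R^d)$.
\end{definition}

The main example of an exponent is $\psi(z)=z^s$, which belongs to $\PP(s,s)$. Finite sums of such powers are also allowed. So is the discrete mixture $\sigma=\sum_{j\in\mathbb{Z}}2^{js}\delta_{2^j}$, because in that case $\lambda\psi'(\lambda)/\psi(\lambda)$ is continuous, periodic in $\log\lambda$, and takes values in $(0,1)$. Besides $T$ itself, the following operators are dominated by $T$.

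\begin{itemize}
\item {\bf Killed processes:} For open $\Omega$, let $-H$ generate the L\'evy process killed on leaving $\Omega$. When $\psi(z)=z^s$ this is the Dirichlet fractional Laplacian.

\item {\bf Magnetic operators:} For $A\in L^2_{\rm loc}(\R^d;\R^d)$ put $H_A=(-\ii\nabla-A)^2$. The diamagnetic inequality \cite{Simon} states that $|e^{-tH_A}f|\le e^{t\Delta}|f|$. Since $e^{-t\psi(H_A)}=\E[e^{-\eta_tH_A}]$, the operator $\psi(H_A)$ is dominated by $T$.

\item {\bf Repulsive potentials:} If $H$ is dominated by $T$ and $W\ge0$ is bounded and measurable, then $H+W$ is dominated by $T$. This follows from the Trotter product formula.
\end{itemize}

\section{The deficit of the return density}\label{sec:deficit}

Let $H$ be dominated by $T$. For $t>0$ the operator $Q_t$ then has a measurable Hermitian kernel with $|q_t(y,z)|\le p_t(y-z)$. By Fubini's theorem, for almost every $x$ the functions $u_t=q_t(\cdot,x)\in L^2(\Omega)$ satisfy
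\begin{equation}\label{traj}
u_{t+a}=Q_au_t,\qquad |u_t|\le p_t(\cdot-x)
\end{equation}
for all rational $t,a>0$. The first relation extends $u_t$ to all real $t>0$, and (\ref{traj}) remains valid. We fix such a point $x$.

The spectral measure of $u_t$ with respect to $H$, multiplied by $e^{2tE}$, does not depend on $t$. We call this measure $\nu_x(\dd E)$, so that
\begin{equation}\label{spectral}
\int_{\R^d}\overline{u_a}\,Q_\zeta u_b\,\dd y=\int_{[0,\infty)}e^{-(a+b+\zeta)E}\,\nu_x(\dd E),\qquad a,b>0,\quad\re\zeta\ge0 .
\end{equation}
The corresponding measure $\nu$ for $T$ is the image of $(2\pi)^{-d}\dd\xi$ under $\xi\mapsto\psi(|\xi|^2)$. The object of this section is the {\it deficit}
\begin{equation}\label{k}
k(t)=k_x(t)=\int_{[0,\infty)}e^{-tE}\,(\nu-\nu_x)(\dd E),\qquad\re t>0 .
\end{equation}
It is holomorphic, and for real $t$ we have $k(t)=\|p_{t/2}\|^2-\|u_{t/2}\|^2\ge0$, where $\|\cdot\|$ is the $L^2$ norm. The deficit can be arbitrarily small. The next theorem says that it is then equally small at complex times.

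\begin{theorem}\label{thm:deficit}
There is a constant $C_*=C_*(d,\alpha,\beta)$ such that
\[
|k(t)|\le C_*\,|t/t_0|^{d+10}\,k(t_0)\qquad\text{for all } t_0>0\text{ and }\re t\ge\tfrac23t_0 .
\]
\end{theorem}

The proof needs some reductions and two lemmas. It uses nothing about $u_t$ except (\ref{traj}). Given $t_0$, choose $\rho>0$ such that $\tilde\psi(z)=(t_0/3)\psi(\rho z)$ satisfies $\tilde\psi(1)=1$. Then $\tilde\psi\in\PP(\alpha,\beta)$. After a translation and a dilation, $(t_0/3)H$ is dominated by $\tilde\psi(-\Delta)$, and (\ref{traj}) holds at the origin for
\[
\tilde u_t(y)=\rho^{-d/2}u_{t_0t/3}(x+y/\sqrt\rho).
\]
The new deficit is $\rho^{-d/2}k(t_0t/3)$. Next, conjugating $H$ by a function of modulus one preserves domination and does not change the deficit, and in this way the phase of $u_1$ can be removed. Hence we may assume that
\begin{equation}\label{normal}
t_0=3,\qquad\psi(1)=1,\qquad x=0,\qquad u_1\ge0 .
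\end{equation}

\begin{lemma}\label{lem:doubling}
We have $k(t)\le Ck(t_0)$ whenever $t_0>0$ and $\frac23t_0\le t\le\frac43t_0$. Consequently $k(t)\le Ct^Nk(3)$ for all real $t\ge2$.
\end{lemma}

\begin{proof}
Assume (\ref{normal}) and write $t=2a$, so that $a$ and $3-a$ lie in $[1,2]$. By (\ref{free}), (\ref{traj}) and (\ref{spectral}),
\begin{align*}
k(2a)&\le2\int p_a\,(p_a-|u_a|)\le C\int p_{3-a}\,(p_a-|u_a|)\\
&\le C\Big(p_3(0)-\int|u_{3-a}|\,|u_a|\Big)\le Ck(3).
\end{align*}
This proves the first claim for every $t_0$, and the second follows by iteration.
\end{proof}

For the rest of the section we assume (\ref{normal}) and write
\[
p=p_1,\qquad v=p-u_1\ge0,\qquad\delta=k(3),\qquad\langle f,g\rangle=\int_{\R^d}fg\,\dd y .
\]
Note that this pairing is bilinear. We define the operators
\[
K_\zeta=P_\zeta-Q_\zeta\quad(\re\zeta\ge0),\qquad\KK=\int_0^\infty e^{-a}K_a\,\dd a=(1+T)^{-1}-(1+H)^{-1}\ind_\Omega .
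\]
A prime marks the same objects built from the operator $H'f=\overline{H\bar f}$. Thus $Q'_\zeta$, $K'_\zeta$ and $\KK'$ are the transposes of $Q_\zeta$, $K_\zeta$ and $\KK$ with respect to $\langle\cdot,\cdot\rangle$.

\begin{lemma}\label{lem:real}
We have $\|v\|^2\le\langle p,v\rangle\le C\delta$. If $|f|\le p$ and $|g|\le p$, then
\[
\|\KK f\|^2+\|\KK'f\|^2\le C\delta,\qquad|\langle f,(\KK+\KK')g\rangle|\le C\delta .
\]
\end{lemma}

\begin{proof}
Since $0\le u_1\le p$, we have $\|v\|^2\le\langle p,v\rangle\le\int(p^2-u_1^2)=k(2)\le C\delta$.

If $0\le U\le S$ and $|r|\le b$ are real numbers, then $S(b-r)\le2(Sb-Ur)$, as one checks separately for $r\ge0$ and $r<0$. We apply this with
\[
S=p(y)p(z),\qquad U=u_1(y)u_1(z),\qquad b=p_a(y-z),\qquad r=\re q_a(y,z),
\]
and integrate in $y$ and $z$. By (\ref{spectral}) and Lemma \ref{lem:doubling},
\begin{equation}\label{pKp}
\re\langle p,K_ap\rangle\le2k(2+a)\le C(1+a)^N\delta,\qquad a>0 .
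\end{equation}
Let $\kappa_a(y,z)=p_a(y-z)-q_a(y,z)$ be the kernel of $K_a$. The kernel of $K_a+K_a'$ is $2\re\kappa_a\ge0$, and therefore
\[
|\langle f,(K_a+K'_a)g\rangle|\le2\re\langle p,K_ap\rangle .
\]
Moreover, domination gives $|\kappa_a(y,z)|^2\le2p_a(y-z)\re\kappa_a(y,z)$. By the Cauchy--Schwarz inequality and (\ref{free}),
\[
|K_af|^2\le2p_{1+a}\,\re K_ap\le C(1+a)^n\,p\,\re K_ap .
\]
Hence $\|K_af\|^2\le C(1+a)^n\re\langle p,K_ap\rangle$. To finish the proof we use (\ref{pKp}), integrate against $e^{-a}\dd a$, and note that $\|\KK'f\|=\|\KK\bar f\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deficit}]
Write $t=2+\zeta$ with $\re\zeta\ge0$, and put $Z=1+|\zeta|\le2|t|$. Since $2n+2=d+10$, we have to show that $|k(2+\zeta)|\le CZ^{2n+2}\delta$. Define
\[
f_w=(1+T)p_{1+w},\qquad g_w=(1+T)^2p_{1+w}.
\]
For $w$ on the segment from $0$ to $\zeta$, Theorem \ref{thm:free}(iii) gives
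\begin{equation}\label{fg}
|p_{1+w}|+|f_w|+|g_w|\le CZ^np .
\end{equation}

Our first step is to express $K_\zeta p$ through $\KK$, by the device used in the proof of the Trotter--Kato theorem \cite[Chapter IX]{Kato}. The function
\[
h_w=(1+H)^{-1}\ind_\Omega f_w=p_{1+w}-\KK f_w
\]
belongs to the domain of $H$. Along the segment we have
\[
\frac{\dd}{\dd w}\,Q_{\zeta-w}h_w=Q_{\zeta-w}(Hh_w+\partial_wh_w)=Q_{\zeta-w}\big(f_w-(1+H)^{-1}\ind_\Omega g_w\big)=Q_{\zeta-w}\KK g_w .
\]
Integrating and rearranging, we obtain
\begin{equation}\label{duhamel}
K_\zeta p=\KK f_\zeta-Q_\zeta\KK f_0+\int_0^\zeta Q_{\zeta-w}\KK g_w\,\dd w .
\end{equation}
The same identity holds with primes. The operators $Q_w$ and $Q'_w$ are contractions, so (\ref{fg}) and Lemma \ref{lem:real} give
\begin{equation}\label{L2}
\|K_\zeta p\|+\|K'_\zeta p\|\le CZ^{n+1}\sqrt\delta .
\end{equation}

Next we pair (\ref{duhamel}) with $p$ and use the identity
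\[
\langle p,Q_w\phi\rangle=\langle p_{1+w},\phi\rangle-\langle K'_wp,\phi\rangle .
\]
By (\ref{L2}), (\ref{fg}) and Lemma \ref{lem:real}, the terms which contain $K'_wp$ add up to at most $CZ^{2n+2}\delta$ in modulus. Thus
\begin{equation}\label{linear}
|\langle p,K_\zeta p\rangle-\Lambda(\KK)|\le CZ^{2n+2}\delta,
\end{equation}
where
\[
\Lambda(\KK)=\langle p,\KK f_\zeta\rangle-\langle p_{1+\zeta},\KK f_0\rangle+\int_0^\zeta\langle p_{1+\zeta-w},\KK g_w\rangle\,\dd w .
\]
The estimate (\ref{linear}) also holds with primes, and $\langle p,K'_\zeta p\rangle=\langle p,K_\zeta p\rangle$. The functional $\Lambda$ is linear, and $|\Lambda(\KK+\KK')|\le CZ^{2n+1}\delta$ by (\ref{fg}) and Lemma \ref{lem:real}. Adding the two versions of (\ref{linear}), we conclude that
\begin{equation}\label{quad}
|\langle p,K_\zeta p\rangle|\le CZ^{2n+2}\delta .
\end{equation}

Finally, $u_1=p-v$ is real, so (\ref{spectral}) gives
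\begin{align*}
k(2+\zeta)&=\langle p,P_\zeta p\rangle-\langle p-v,Q_\zeta(p-v)\rangle\\
&=\langle p,K_\zeta p\rangle+2\langle v,p_{1+\zeta}\rangle-\langle v,K_\zeta p+K'_\zeta p\rangle-\langle v,Q_\zeta v\rangle .
\end{align*}
Each of the four terms is at most $CZ^{2n+2}\delta$ in modulus, by (\ref{quad}), (\ref{fg}), (\ref{L2}) and the first statement of Lemma \ref{lem:real}.
\end{proof}

\section{Pointwise bounds for Riesz means}\label{sec:riesz}

For $m,\lambda>0$ define
\[
e_m(\lambda)=\frac1{(2\pi)^d}\int_{\R^d}\big(\lambda-\psi(|\xi|^2)\big)_+^m\,\dd\xi,\qquad
e^H_m(\lambda,x)=\int(\lambda-E)_+^m\,\nu_x(\dd E).
\]
These are the diagonal values of the kernels of $(\lambda-T)_+^m$ and $(\lambda-H)_+^m$. Domination compares the two heat kernels. The next theorem shows that it also compares the Riesz means of high order, with no loss in the constant.

\begin{theorem}\label{thm:local}
There is $m_0=m_0(d,\alpha,\beta)<\infty$ with the following property. If $H$ is dominated by $T$ and $m\ge m_0$, then for almost every $x$ and all $\lambda>0$
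\[
\tfrac12\lambda^m\,k_x\Big(\frac{m+1}\lambda\Big)\le e_m(\lambda)-e^H_m(\lambda,x)\le\tfrac32\lambda^m\,k_x\Big(\frac{m+1}\lambda\Big).
\]
In particular $e_m^H(\lambda,x)\le e_m(\lambda)$.
\end{theorem}

\begin{proof}
Put $M=m+1$, $t_0=M/\lambda$ and $\ell=d+10$, and assume that $M>\ell+2$. We integrate the absolutely convergent formula
\[
(\lambda-E)_+^m=\frac{\Gamma(M)}{2\pi\ii}\int_{t_0+\ii\R}e^{(\lambda-E)t}\,t^{-M}\,\dd t
\]
against $\nu-\nu_x$, and substitute $t=t_0(1+\ii y)$. This gives
\[
e_m(\lambda)-e_m^H(\lambda,x)=\lambda^m\int_\R w(y)\,k\big(t_0(1+\ii y)\big)\,\dd y,\qquad
w(y)=\frac{\Gamma(M)e^M}{2\pi M^{M-1}}\,\frac{e^{\ii My}}{(1+\ii y)^M}.
\]
The case $E=0$ of the same formula shows that $\int w=1$. By Stirling's formula, $|w(y)|\le\frac12\sqrt M(1+y^2)^{-M/2}$. Theorem \ref{thm:deficit} and Cauchy's estimate on discs of radius $t_0/3$ yield
\[
\big|k\big(t_0(1+\ii y)\big)-k(t_0)\big|\le3\cdot2^\ell C_*\,|y|\,(1+y^2)^{\ell/2}\,k(t_0).
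\]
Since $\int_\R|y|(1+y^2)^{-(M-\ell)/2}\dd y=2/(M-\ell-2)$, we obtain
\[
\big|e_m(\lambda)-e_m^H(\lambda,x)-\lambda^mk(t_0)\big|\le\frac{3\cdot2^\ell C_*\sqrt M}{M-\ell-2}\,\lambda^mk(t_0).
\]
It remains to choose $m_0$ so large that the fraction is at most $1/2$ for all $m\ge m_0$.
\end{proof}

\begin{corollary}\label{cor:local}
Let $H$ be dominated by $T$, and let $\phi_j$ be orthonormal eigenfunctions of $H$ with eigenvalues $E_j$. For $m\ge m_0$, $\lambda>0$ and almost every $x$,
\[
\sum_j(\lambda-E_j)_+^m\,|\phi_j(x)|^2\le e_m(\lambda).
\]
\end{corollary}

\begin{proof}
For almost every $x$ and all $j$ we have $\int\overline{u_1}\,\phi_j=Q_1\phi_j(x)=e^{-E_j}\phi_j(x)$. Hence $\nu_x$ is at least the sum of the point masses $|\phi_j(x)|^2$ placed at $E_j$.
\end{proof}

For the Dirichlet fractional Laplacian this is a pointwise form, at high order, of the Berezin--Li--Yau inequality. It should be compared with the pointwise bound at the end of \cite[Section 4.1]{FrankReview}, which is deduced from the real-time heat kernel and carries an excess factor.

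\begin{remark}
The condition $\beta<1$ cannot be dropped. For the Dirichlet Laplacian on $(0,\infty)$ we have
\[
e_m(\lambda)-e^H_m(\lambda,x)=\frac1\pi\int_0^{\sqrt\lambda}(\lambda-\xi^2)^m\cos(2\xi x)\,\dd\xi .
\]
This is a positive multiple of the Bessel function $J_{m+1/2}(2\sqrt\lambda\,x)$, so it changes sign for every $m$. There is a classical scalar precedent for this contrast, due to Kuttner \cite{Kuttner} and Golubov \cite{Golubov}. The function $(1-|\xi|^{2s})_+^m$ is positive definite for large $m$ when $s<1$, and for no $m$ when $s=1$.
\end{remark}

\section{Sharp Lieb--Thirring inequalities}\label{sec:LT}

We now come to the main result. The idea is to build up the potential in horizontal layers, and to apply Corollary \ref{cor:local} with $\lambda$ equal to the height reached so far.

\begin{theorem}\label{thm:LT}
Let $H$ be dominated by $T$, and let $\gamma\ge\gamma_0:=m_0+1$. Let $V\ge0$ be a measurable function on $\Omega$ for which the integral below is finite. Then $H-V$ is well defined as a form sum, and
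\begin{equation}\label{main}
\tr(H-V)_-^\gamma\le\frac1{(2\pi)^d}\int_\Omega\int_{\R^d}\big(\psi(|\xi|^2)-V(x)\big)_-^\gamma\,\dd\xi\,\dd x .
\end{equation}
\end{theorem}

\begin{proof}
The right-hand side equals $\int e_\gamma(V(x))\dd x$, where $e_\gamma(0)=0$. Assume first that $V\ne0$ is bounded and has bounded support. Fix an integer $J\ge1$, and for $0\le i\le J$ put
\[
h=\|V\|_\infty/J,\qquad V_i=\min(V,ih).
\]
By domination, $V_ie^{-tH}$ is a Hilbert--Schmidt operator for each $t>0$. Hence $V_i$ is relatively compact, and the negative spectrum of $H-V_i$ is discrete.

Fix $i\ge1$ and write $U=V_i-V_{i-1}\ge0$. Let $-\varepsilon_j$ be the negative eigenvalues of $H-V_i$, with orthonormal eigenfunctions $\phi_j$. The operator $H+(ih-V_i)$ is dominated by $T$, and $\phi_j$ is its eigenfunction with eigenvalue $ih-\varepsilon_j$. Corollary \ref{cor:local} with $\lambda=ih$ gives
\begin{equation}\label{layer}
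\sum_j\varepsilon_j^{\gamma-1}|\phi_j(x)|^2\le e_{\gamma-1}(ih)\qquad\text{for almost every }x .
\end{equation}
The function $E\mapsto E_-^\gamma$ is convex. Jensen's inequality, followed by the tangent line bound at $-\varepsilon_j$, shows that
\[
\int\overline{\phi_j}\,(H-V_{i-1})_-^\gamma\,\phi_j\ge\Big(-\varepsilon_j+\int U|\phi_j|^2\Big)_-^\gamma\ge\varepsilon_j^\gamma-\gamma\,\varepsilon_j^{\gamma-1}\int U|\phi_j|^2 .
\]
We sum over $j$ and use (\ref{layer}) to find
\[
\tr(H-V_i)_-^\gamma\le\tr(H-V_{i-1})_-^\gamma+\gamma\,e_{\gamma-1}(ih)\int(V_i-V_{i-1})\,\dd x .
\]
Here $V_i(x)-V_{i-1}(x)$ is the length of $[(i-1)h,ih]\cap[0,V(x)]$. Since $H\ge0$ and $e_{\gamma-1}$ is increasing, summation over $i$ gives
\[
\tr(H-V)_-^\gamma\le\int_\Omega\int_0^{V(x)}\gamma\,e_{\gamma-1}(\lambda+h)\,\dd\lambda\,\dd x .
\]
Letting $J\to\infty$ and using $e_\gamma'=\gamma e_{\gamma-1}$, we obtain (\ref{main}).

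For general $V$ we take bounded functions $V^{(l)}\uparrow V$ with bounded supports. By (\ref{scaling}) we have $e_\gamma(R\lambda)\le R^{\gamma+d/(2\alpha)}e_\gamma(\lambda)$ for $R\ge1$. The case already proved therefore bounds $H-RV^{(l)}$ from below, uniformly in $l$, for each $R\ge1$. Thus $V$ is form bounded with respect to $H$, with relative bound zero. Each min-max value of $H-V^{(l)}$ decreases to the corresponding value for $H-V$, because the quadratic forms converge uniformly on the unit sphere of any finite-dimensional subspace of the form domain. Monotone convergence completes the proof.
\end{proof}

\begin{corollary}\label{cor:frac}
For every $d\ge1$ and $0<s<1$ there is $\gamma_0(d,s)<\infty$ such that
\[
L_{\gamma,d,s}=L^{\rm cl}_{\gamma,d,s}\qquad\text{for all }\gamma\ge\gamma_0(d,s).
\]
Moreover, for these $\gamma$, all $A\in L^2_{\rm loc}(\R^d;\R^d)$ and all $0\le V\in L^{\gamma+d/(2s)}(\R^d)$,
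\[
\tr\big(|-\ii\nabla-A|^{2s}-V\big)_-^\gamma\le L^{\rm cl}_{\gamma,d,s}\int_{\R^d}V(x)^{\gamma+\frac d{2s}}\,\dd x .
\]
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:LT} with $\psi(z)=z^s$ and $H=\psi(H_A)$. In this case $e_\gamma(\lambda)=L^{\rm cl}_{\gamma,d,s}\lambda^{\gamma+d/(2s)}$. The reverse inequality between the constants is (\ref{Lcl}).
\end{proof}

\section{Exact identities for the Cauchy process}\label{sec:cauchy}

By the argument of Aizenman and Lieb \cite{AL}, if equality holds in (\ref{Lcl}) for some $\gamma$, then it holds for every larger order. Let $\gamma_c(d,s)$ be the infimum of the orders for which it holds. Corollary \ref{cor:frac} says that $\gamma_c(d,s)$ is finite. We close by showing that it can exceed the value $3/2$ known for the Laplacian on the line.

Let $d=1$ and $D=-\ii\,\dd/\dd x$, so that $-|D|$ generates the Cauchy process. Let $F$ be a non-constant rational Pick function which is real on $\R$. Its zeros and poles are real and interlace, so it is a finite version of the functions used in \cite{KKP}. Define
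\[
B=\frac{F-\ii}{F+\ii},\qquad V=\frac{B'}{\ii B}=\frac{2F'}{1+F^2}.
\]
Then $B$ is a finite Blaschke product, with zeros in the upper half-plane and poles in the lower one. On $\R$ the potential $V$ is rational, positive and $O(x^{-2})$ at infinity. When $B$ is a power of $(x-\ii)/(x+\ii)$, the operator $|D|-V$ was analysed by Lenzmann and Schikorra \cite{LS}.

\begin{theorem}\label{thm:cauchy}
The operator $(|D|-V)_-$ has the kernel
\[
G(x,y)=\frac{|B(x)-B(y)|^2}{2\pi(x-y)^2}.
\]
Moreover, the two sides of (\ref{main}) with $H=|D|$ are equal for $\gamma=1$ and for $\gamma=2$:
\[
\tr(|D|-V)_-=\frac1{2\pi}\int_\R V^2\,\dd x,\qquad\tr(|D|-V)_-^2=\frac1{3\pi}\int_\R V^3\,\dd x .
\]
\end{theorem}

\begin{proof}
We also write $G$ for the operator with this kernel. The formula
\[
|D|f(x)=\frac1\pi\,{\rm p.v.}\!\int_\R\frac{f(x)-f(y)}{(x-y)^2}\,\dd y
\]
shows that $G=\frac12(B|D|\bar B+\bar B|D|B)-|D|$. Since $BD\bar B=D-V$ and $\bar BDB=D+V$, it follows that
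\[
|D|-V=S-G,\qquad\text{where}\quad S=BD_+\bar B+\bar BD_-B\ge0 .
\]
We have $G(x,y)=2\pi|\Pi(x,y)|^2$, where
\[
\Pi(x,y)=\frac{\ii\,\big(1-B(x)\overline{B(y)}\big)}{2\pi(x-y)}
\]
is the Pick kernel of $B$. The latter is positive semidefinite, so $G\ge0$ by the Schur product theorem. As a function of $x$, the kernel
\[
G(x,y)=\frac{\big(B(x)-B(y)\big)\big(1/B(x)-1/B(y)\big)}{2\pi(x-y)^2}
\]
is rational and vanishes at infinity, and its poles are among those of $B$ and $1/B$, counted with multiplicity. Hence $G$ has finite rank. If $f$ is in the range of $G$, then $Bf$ has poles only in the lower half-plane and $f/B$ has poles only in the upper one. This means that $D_-(Bf)=0$ and $D_+(\bar Bf)=0$. Thus $SG=0$, and we conclude that $G=(|D|-V)_-$.

Since $G(x,x)=V(x)^2/(2\pi)$, the first trace formula follows. Now let $\phi$ be a normalized eigenfunction with eigenvalue $-\varepsilon<0$. Its energy is stationary under dilations, which gives $\int\bar\phi\,|D|\phi=-\int xV'|\phi|^2$. Therefore $\varepsilon=\int(V+xV')|\phi|^2$. Multiplying by $\varepsilon$ and summing over the eigenvalues, we obtain
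\[
\tr G^2=\int_\R(V+xV')\,\frac{V^2}{2\pi}\,\dd x=\frac1{3\pi}\int_\R V^3\,\dd x .\qedhere
\]
\end{proof}

\begin{corollary}
We have $2\le\gamma_c(1,\frac12)<\infty$.
\end{corollary}

\begin{proof}
Take $F(x)=x$, so that $V=2/(1+x^2)$. Both traces in Theorem \ref{thm:cauchy} equal $1$, so the negative spectrum consists of the simple eigenvalue $-1$. Hence $\tr(|D|-V)_-^\gamma=1$ for all $\gamma>0$. The function $\gamma\mapsto(2\pi)^{-1}\iint(V(x)-|\xi|)_+^\gamma\,\dd\xi\,\dd x$ is strictly convex and equals $1$ at $\gamma=1$ and at $\gamma=2$. It is therefore smaller than $1$ in between, so the inequality in (\ref{Lcl}) is strict for $1<\gamma<2$.
\end{proof}

The potentials of Theorem \ref{thm:cauchy} play at $\gamma=2$ the part that reflectionless potentials play for $-\dd^2/\dd x^2$ at $\gamma=3/2$. This suggests that $\gamma_c(1,\frac12)=2$, which we have not been able to prove.

\end{document}
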